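# Stable envelopes in Donaldson–Thomas cohomology, R-matrices, and Calabi–Yau threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We develop the theory of stable envelopes for the Donaldson–Thomas (DT) sheaf, with no global critical chart.

* For an oriented $(-1)$-shifted symplectic scheme with a torus action, projective over an affine scheme, we define stable envelopes intrinsically and give a necessary and sufficient condition for their existence. We apply it to based quasimaps to Nakajima varieties.
* For every smooth projective Calabi–Yau threefold, we construct solutions of the Yang–Baxter equation on the DT cohomology of framed semistable sheaves of dimension at most one. The positive half of the Lie superalgebra of symmetries of these R-matrices is the BPS Lie algebra, and the negative half is its dual.

The second result is the analogue for Calabi–Yau threefolds of Okounkov's conjecture, with Kac polynomials replaced by BPS invariants.

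## 1. Introduction

### 1.1. Overview

Maulik and Okounkov [MO] used stable envelopes to attach R-matrices, and hence a Lie algebra and a Yangian, to every quiver. Okounkov conjectured that the root multiplicities of this Lie algebra are given by Kac polynomials. This was proved by Botta–Davison [BD] and Schiffmann–Vasserot [SV]. In the form given in [BD], the positive half of the Lie algebra is the BPS Lie algebra of the quiver.

Cao, Okounkov, Zhou and Zhou [COZZ1, COZZ2] extended stable envelopes to critical loci in symmetric GIT quotients. Their construction takes place on the smooth ambient space. Botta and Tamagni [BT] showed that the space of based quasimaps has two very different global critical presentations, and proposed to construct stable envelopes that depend only on the $(-1)$-shifted symplectic structure. The need is greater for sheaves on a projective Calabi–Yau threefold, whose moduli stacks do not come with any global chart.

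Without an ambient space there is no normal bundle, and the local envelopes are morphisms in derived categories, which need not glue. Our starting point is that only *leading terms* in the equivariant variables have to be controlled. These are morphisms of perverse sheaves, so they can be computed locally.

### 1.2. Intrinsic stable envelopes

Let $Y$ be an oriented $(-1)$-shifted symplectic scheme with an action of a torus $T$ preserving these structures, and projective over an affine scheme (see §2.1 for a more general setting). Fix a subtorus $A\subset T$ and a generic cocharacter $\sigma$ of $A$. Hyperbolic localization gives a map
$$\operatorname{res}:H_T(Y,\varphi_Y)\longrightarrow H_T(Y^A,\varphi_{Y^A})_{\rm loc}.$$
For smooth $Y$, it is restriction divided by the repelling Euler class. The *stable envelope* of a class $v\in H_{T/A}(Y^A,\varphi_{Y^A})$ is a class, supported on the attracting locus, whose image under $\operatorname{res}$ is $v$ plus terms of negative degree in $\operatorname{Lie}A$.

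Stable envelopes always exist in rank one. In particular, they exist on the fixed locus of $\ker\alpha$ for every wall $\alpha$. Let $S^\alpha_{F'F}$ be the entries of $\operatorname{res}\circ\operatorname{Stab}$ on this locus, where $F,F'$ are components of $Y^A$. Let $J_\alpha(F)$ be the number of attracting minus the number of repelling weights in the Zariski tangent space at a point of $F$, with the multiples of $\alpha$ omitted.

**Theorem A.** *Stable envelopes are unique. They exist if and only if*
$$\deg S^\alpha_{F'F}<\tfrac12\big(J_\alpha(F)-J_\alpha(F')\big)\tag{1}$$
*for all walls $\alpha$ and all $F'\neq F$. In particular, they exist if $J_\alpha(F')\le J_\alpha(F)$ whenever $F'$ lies below $F$ in the attracting order of the wall $\alpha$.*

If the tangent spaces at the fixed points are self-dual, then $J_\alpha=0$ and the condition holds. This is the situation of [MO] and of the main existence theorem of [COZZ1]. For quasimaps, Theorem A gives stable envelopes for the framing torus as soon as the *intermediate* shifts are antidominant. The two outer shifts are arbitrary (Corollary 3.5).

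### 1.3. Calabi–Yau threefolds and their BPS Lie algebras

Let $Z$ be a smooth polarized projective threefold with trivial canonical bundle. Let $\mathcal C$ be the category of Gieseker semistable sheaves with Hilbert polynomial $d\cdot p$, where $p$ is fixed and $d\in\mathbb N$ is the multiplicity. We assume that the Euler form vanishes on $\mathcal C$. This is automatic for sheaves of dimension at most one.

The cohomological Hall algebra of $\mathcal C$ [KPS] contains the BPS Lie superalgebra
$$\mathfrak g^{\rm BPS}=\bigoplus_{d>0}H\big(M_d,\mathcal{BPS}_d[-1]\big),$$
where $M_d$ is the coarse moduli space [DM, BDIKP]. The Hall product is known in general only up to signs. We fix these in §4.4, so no hypothesis on orientation data is needed.

For $n$ large relative to $d$, let $P_{n,d}$ be the moduli space of Joyce–Song pairs $\mathcal O_Z(-n)\to E$ with $E\in\mathcal C$ of multiplicity $d$ [JS]. For zero-dimensional sheaves it is $\operatorname{Hilb}^d(Z)$. Let $\mathbf F_{n,d}$ be its cohomology with coefficients in the pullback of the DT sheaf, tensored with $\mathbb K=\mathbb Q(\hbar)$. We denote by $|0\rangle$ the generator of $\mathbf F_{n,0}$, and by $\langle0|$ the dual functional.

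**Theorem B.** *For $m,n$ large relative to $d$, stable envelopes define rational operators*
$$R_{m,n}(u)=1+\frac ru+O(u^{-2})\qquad\text{on}\quad\bigoplus_{d'+d''=d}\mathbf F_{m,d'}\otimes\mathbf F_{n,d''}.$$
*They satisfy $R_{21}(-u)R_{12}(u)=1$ and the Yang–Baxter equation*
$$R_{12}(a_1-a_2)R_{13}(a_1-a_3)R_{23}(a_2-a_3)=R_{23}(a_2-a_3)R_{13}(a_1-a_3)R_{12}(a_1-a_2).$$

A *symmetry of degree* $e\in\mathbb Z$ is a family of maps $x:\mathbf F_{n,d}\to\mathbf F_{n,d+e}$ such that $\Delta x=x\otimes1+1\otimes x$ commutes with $R_{m,n}$. In each multiplicity, the maps are given and the condition is imposed for all sufficiently large $m,n$, and families that eventually agree are identified. Symmetries form a Lie superalgebra $\mathfrak g=\bigoplus_e\mathfrak g_e$.

**Theorem C.**

1. *The Hall action $b\mapsto e_b$ is an isomorphism of Lie superalgebras $\mathfrak g^{\rm BPS}\otimes\mathbb K\cong\bigoplus_{d>0}\mathfrak g_d$.*
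2. *For $d>0$ there is a perfect pairing $\mathfrak g_{-d}\times\mathfrak g_d\to\mathbb K$, determined by $[y,x]|0\rangle=\hbar\,d\,p(n)\,(y,x)|0\rangle$. These pairings are invariant under all brackets between nonzero degrees.*
3. *The component of $r$ that raises the multiplicity in the first factor by $d\ne0$ is the canonical tensor in $\mathfrak g_d\otimes\mathfrak g_{-d}$.*

By (3), the space $\mathfrak g_d$ for $d\neq0$ is spanned by matrix coefficients of $r$, which is the definition used in [MO]. The isomorphism in (1) respects the grading by Chern character. For one-dimensional sheaves of class $\beta$ and Euler characteristic one, the root space is the DT cohomology of the space of stable sheaves. Up to sign, its Euler characteristic is Katz's genus zero Gopakumar–Vafa invariant [Ka].

### 1.4. Further directions and related works

**1.4.1. Stable envelopes.** Solving the interpolation problem one wall at a time is modeled on Okounkov's inductive construction for smooth varieties [Ok]. The use of hyperbolic restriction goes back to Nakajima [N2]. The need for an antidominance condition was observed for quivers in [COZZ1].

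**1.4.2. BPS Lie algebras.** Part 2 uses two ideas from [BD]: the inclusion of the BPS sheaf is a nonabelian stable envelope, and BPS classes act by Hall commutators. Recovering a symmetry from its action on the vacuum follows [MO]. For quivers with potential, a version of Okounkov's conjecture is formulated in [COZZ2], and related work by Botta and collaborators is announced in [BT].

**1.4.3. The Cartan part.** Harvey and Moore [HM] proposed that the BPS states of a threefold should form an algebra of generalized Kac–Moody type. Theorem C supplies a triangular decomposition and an invariant pairing. We do not compute $\mathfrak g_0$, nor do we give a presentation of $\mathfrak g$.

### 1.5. Structure of the paper

In Part 1 we prove Theorem A and apply it to quasimaps. In Part 2 we prove Theorems B and C.

### 1.6. Conventions

* Schemes are separated and of finite type over $\mathbb C$. Sheaves have rational coefficients.
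* We write $\mathbb Q^{\rm vir}_U=\mathbb Q_U[\dim U]$, and $\phi_f$ for the perverse exact vanishing cycle functor.
* An equivariant complex is perverse if its underlying complex is. For a torus, equivariant perverse sheaves form a full subcategory of perverse sheaves. In particular, they and their morphisms descend to the quotient by any subtorus that acts trivially.
* Brackets, tensor products and flips are taken in the super sense.

# PART 1. STABLE ENVELOPES FOR THE DT SHEAF

## 2. Setup

### 2.1. Hyperbolic localization

A $T$-scheme $Y$ is *admissible* if it has an invariant d-critical structure, an equivariant orientation, and equivariant maps $Y\to Y_0\to B$ of the following kind. The first is projective, with an equivariant relatively ample line bundle. The second is affine, and $T$ acts trivially on $B$. Let $\varphi_Y$ be the DT sheaf [BBDJS].

Let $\tau$ be a cocharacter of $T$ and $\mathcal G$ an equivariant complex. On each component $F$ of $Y^\tau$ set
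$$\operatorname{hyp}_\tau\mathcal G=(\Gamma_{\operatorname{Attr}(F)}\mathcal G)|_F .$$
There is a natural map $\operatorname{hyp}_\tau\mathcal G\to\mathcal G|_{Y^\tau}$. For $y\in Y^\tau$ put $I_\tau(y)=\dim (T_yY)^{>0}-\dim (T_yY)^{<0}$.

**Theorem 2.1** ([De], [KPS]). *The function $I_\tau$ is locally constant, $Y^\tau$ inherits an oriented d-critical structure, and $\operatorname{hyp}_\tau\varphi_Y\cong\varphi_{Y^\tau}[I_\tau]$.*

### 2.2. Localization and degrees

For a subtorus $A'\subset T$, let $\Sigma_{A'}\subset H_T(\mathrm{pt})$ be the multiplicative set generated by the linear forms that do not vanish on $\operatorname{Lie}A'$. We use the localization theorem in the following form; cf. [KR].

**Lemma 2.2.** *Assume $Y^\tau=Y^{A'}$, with inclusion $\iota$. The maps $\mathcal G\to\iota_*\iota^*\mathcal G\leftarrow\iota_*\operatorname{hyp}_\tau\mathcal G$ become isomorphisms once $\Sigma_{A'}$ is inverted in all graded Hom spaces.*

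*Proof.* Both cones are obtained, by $H_T(\mathrm{pt})$-linear functors, from complexes on invariant open sets without $A'$-fixed points. The equivariant cohomology of such a set is killed by an element of $\Sigma_{A'}$. Hence so is the identity of each cone. ∎

Fix a splitting $T=A\times T'$ and a cocharacter $\sigma$ of $A$ with $Y^\sigma=Y^A$. Set
$$V_F=H_{T'}(F,\varphi_F),\qquad V=\bigoplus_FV_F,$$
so that $H_T(F,\varphi_F)=V_F[\mathfrak a]$, where $\mathfrak a=\operatorname{Lie}A$. Theorem 2.1 and Lemma 2.2 give
$$\operatorname{res}=(\operatorname{res}_F):H_T(Y,\varphi_Y)\to V[\mathfrak a]_{\rm loc}:=\Sigma_A^{-1}V[\mathfrak a].$$

For $x=v/s\in V[\mathfrak a]_{\rm loc}$, set $\deg x=\deg v-\deg s$, where degrees are polynomial degrees on $\mathfrak a$. The *leading term* $\operatorname{lt}(x)\in V\otimes\mathbb Q(\mathfrak a)$ is the ratio of the top homogeneous parts of $v$ and $s$. Its poles lie on rational hyperplanes. The degree of an operator is the largest amount by which it raises degrees, with $\deg0=-\infty$.

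Perversity enters through the following observation.

**Lemma 2.3.** *Let $\mathcal P,\mathcal P'$ be equivariant perverse sheaves on a scheme with trivial $A$-action. A localized morphism $\mathcal P\to\mathcal P'[k]$ has degree at most $k/2$. Its part of degree $k/2$ lies in $\operatorname{Hom}(\mathcal P,\mathcal P')\otimes\mathbb Q(\mathfrak a)$.*

*Proof.* We have $\operatorname{Ext}^*_T(\mathcal P,\mathcal P')=\operatorname{Ext}^*_{T'}(\mathcal P,\mathcal P')[\mathfrak a]$, and the negative Ext groups vanish. ∎

### 2.3. The attracting filtration

Let $\prec$ be generated by the relations $F'\prec F$ for distinct components with $\overline{\operatorname{Attr}(F)}\cap\operatorname{Attr}(F')\neq\emptyset$. Locally over $B$, the scheme $Y$ is closed in the product of $B$, an affine space and a projective space, with linear actions. Hence the union of all attracting sets is closed. Moreover, the weight of the ample bundle is strictly monotone for $\prec$, so $\prec$ is a partial order.

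Number the components $F_1,\dots,F_s$ compatibly with $\prec$. Let $\mathcal M_k$ be the equivariant cohomology of $\varphi_Y$ with supports in the closed set $\bigcup_{l\le k}\operatorname{Attr}(F_l)$, and put $\mathcal M=\mathcal M_s$.

**Lemma 2.4.** *The map $\operatorname{res}$ embeds $\mathcal M_k$ in $\bigoplus_{l\le k}V_{F_l}[\mathfrak a]_{\rm loc}$, and there are exact sequences*
$$0\to\mathcal M_{k-1}\to\mathcal M_k\xrightarrow{\operatorname{res}_{F_k}}V_{F_k}[\mathfrak a]\to0 .$$

*Proof.* By contraction and Theorem 2.1, the cohomology with supports in $\operatorname{Attr}(F_k)$ is $V_{F_k}[\mathfrak a]$. By Lemma 2.2, the long exact sequence of supports splits after inverting $\Sigma_A$. By induction $\mathcal M_{k-1}$ has no $\Sigma_A$-torsion. So the connecting map vanishes, and $\mathcal M_k$ has no $\Sigma_A$-torsion either. ∎

## 3. Existence of stable envelopes

### 3.1. Leading terms

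**Definition 3.1.** A *stable envelope* is a map $\operatorname{Stab}:V\to\mathcal M$ such that $\deg(\operatorname{res}\operatorname{Stab}(v)-v)<0$ for all $v$.

**Lemma 3.2.**

1. *A stable envelope is unique, linear over $H_{T'}(\mathrm{pt})$, and triangular for $\prec$. It extends to an isomorphism $V[\mathfrak a]\cong\mathcal M$. If it exists, then $\operatorname{lt}(\operatorname{res}m)$ is a polynomial for every $m\in\mathcal M$.*
2. *It exists provided that $\operatorname{lt}(\operatorname{res}m)$ is a polynomial whenever $\deg\operatorname{res}m\geq0$. In particular, it exists if $\dim A=1$.*

*Proof.* (1) By Lemma 2.4, the last nonzero component of $\operatorname{res}m$ is a polynomial. So $\deg\operatorname{res}m<0$ forces $m=0$, which gives uniqueness and linearity. For the same reason $\operatorname{Stab}(V_{F_k})\subset\mathcal M_k$, and $\operatorname{res}_{F_k}\operatorname{Stab}$ is the identity on $V_{F_k}$. Since this holds for every compatible numbering, we get triangularity and the isomorphism. Finally, $\operatorname{lt}(\operatorname{res}\operatorname{Stab}q)=\operatorname{lt}(q)$ for $q\in V[\mathfrak a]$.

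(2) Assume that $\operatorname{Stab}$ is constructed on $V_{F_l}$ for $l<k$, and lift $v\in V_{F_k}$ to $m\in\mathcal M_k$. If $\operatorname{res}m-v$ has nonnegative degree, then its leading term $q$ is a polynomial with components $l<k$. Replacing $m$ by $m-\operatorname{Stab}(q)$ lowers the degree, and we repeat. In rank one, every homogeneous rational function of nonnegative degree is a polynomial. ∎

### 3.2. Walls

Let $\alpha$ be a primitive character of $A$, and set $A_\alpha=\ker\alpha$ and $Y^\alpha=Y^{A_\alpha}$. We call $\alpha$ a *wall* if $Y^\alpha\neq Y^A$ and $\alpha(\sigma)>0$. The subscript $(\alpha)$ denotes the inversion of $\Sigma_{A_\alpha}$. Leading terms of elements of $V[\mathfrak a]_{(\alpha)}$ have no pole along $\alpha=0$.

Fix a wall $\alpha$ and a cocharacter $\tau$ of $A_\alpha$ with $Y^\tau=Y^\alpha$. Let $V'=\bigoplus V'_F$ be the space attached to $(Y^\alpha,\sigma)$. The rank one torus $A/A_\alpha\subset T/A_\alpha$ has a stable envelope on $Y^\alpha$. Let $S^\alpha=(S^\alpha_{F'F})$ be its composition with $\operatorname{res}$, extended linearly to $V'[\mathfrak a]_{\rm loc}$. It is unitriangular. Its off-diagonal entries have negative degree, and depend on $\mathfrak a$ only through $\alpha$.

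**Lemma 3.3.** *There is a block diagonal isomorphism $D=\bigoplus D_F:V'[\mathfrak a]_{(\alpha)}\to V[\mathfrak a]_{(\alpha)}$ such that*
$$(\operatorname{res}\mathcal M)_{(\alpha)}=DS^\alpha\big(V'[\mathfrak a]_{(\alpha)}\big).$$
*The operator $D_F$ shifts degrees by exactly $\delta_F=\frac12(J_\alpha(F)-I_\tau(F))$. Moreover, $\operatorname{lt}(D_Fx)$ has a pole along $\alpha=0$ if and only if $\operatorname{lt}(x)$ does.*

*Proof.* Theorem 2.1 and Lemma 2.2 give an isomorphism $\theta:\iota_*\varphi_{Y^\alpha}[I_\tau]\to\varphi_Y$ after inverting $\Sigma_{A_\alpha}$. Set $D=\operatorname{hyp}_\sigma(\theta)$.

The attracting locus of $Y^\alpha$ is its intersection with the attracting locus of $Y$. Hence $\theta$ identifies $\mathcal M_{(\alpha)}$ with the corresponding module for $Y^\alpha$. The formula follows from Lemma 3.2(1) for $Y^\alpha$, because $\operatorname{res}$ is natural in the sheaf.

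The index of $\sigma$ at $F$ is $I_\sigma(F)$ on $Y$, and $I_\sigma(F)-J_\alpha(F)$ on $Y^\alpha$. So $D_F$ is a localized morphism of cohomological degree $2\delta_F$ between perverse sheaves. By Lemma 2.3, $\deg D_F\le\delta_F$ and $\deg D_F^{-1}\le-\delta_F$. The leading terms of $D_F$ and $D_F^{-1}$ are therefore mutually inverse, and neither has a pole along $\alpha=0$. ∎

*Proof of Theorem A.* If $S^\alpha_{F'F}\neq0$, then $F$ and $F'$ lie in one connected component of $Y^\alpha$, on which $I_\tau$ is constant. So (1) reads
$$\delta_{F'}+\deg S^\alpha_{F'F}<\delta_F.$$

Assume that (1) holds. Then $DS^\alpha D^{-1}-1$ has negative degree. For $m\in\mathcal M$, Lemma 3.3 gives $\operatorname{res}m=DS^\alpha D^{-1}w$ with $w\in V[\mathfrak a]_{(\alpha)}$. Hence $\operatorname{lt}(\operatorname{res}m)=\operatorname{lt}(w)$ has no pole along the wall $\alpha=0$. If $Y^\alpha=Y^A$, then $\operatorname{res}m\in V[\mathfrak a]_{(\alpha)}$ by Lemma 2.2, and again there is no pole. So $\operatorname{lt}(\operatorname{res}m)$ is a polynomial, and Lemma 3.2(2) applies.

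Conversely, assume that the stable envelope exists. By Lemma 3.2(1), leading terms of elements of $(\operatorname{res}\mathcal M)_{(\alpha)}$ have no pole along $\alpha=0$. Take $0\ne v\in V'_F$ and put $x=DS^\alpha v$. Its component at $F$ has degree $\delta_F$. Every other nonzero component $D_{F'}S^\alpha_{F'F}v$ has a leading term with a pole along $\alpha=0$, because $\operatorname{lt}(S^\alpha_{F'F}v)$ is a vector times a negative power of $\alpha$. None of these components can contribute to $\operatorname{lt}(x)$, so they all have degree less than $\delta_F$. This is (1).

The last statement follows from $\deg S^\alpha_{F'F}<0$ and triangularity. ∎

### 3.3. The triangle lemma

Let $A'\subset A$ be a subtorus with generic cocharacter $\tau$, and assume $\sigma=N\tau+\sigma_0$ with $N\gg0$. Hyperbolic restriction is transitive, so $\operatorname{res}_\sigma=\operatorname{res}_{\sigma/\tau}\operatorname{res}_\tau$. Here $\sigma/\tau$ refers to the action of $A/A'$ on $Y^{A'}$.

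**Proposition 3.4.** *If the three envelopes exist, then $\operatorname{Stab}_\sigma=\operatorname{Stab}_\tau\circ\operatorname{Stab}_{\sigma/\tau}$.*

*Proof.* As in Lemma 3.3, $\operatorname{res}_\tau\operatorname{Stab}_\sigma(v)=\operatorname{Stab}_{\sigma/\tau}(w)$ for some $w\in\Sigma_{A'}^{-1}V[\mathfrak a]$. Applying $\operatorname{res}_{\sigma/\tau}$ and comparing leading terms gives $\deg(w-v)<0$. An element of $\Sigma_{A'}$ has the same degree for $A$ and for $A'$, so $w-v$ also has negative degree for $A'$. The class $\operatorname{Stab}_\sigma(v)$ is supported on the attracting locus of $\tau$. Hence it satisfies the definition of $\operatorname{Stab}_\tau(\operatorname{Stab}_{\sigma/\tau}v)$. ∎

### 3.4. Based quasimaps

We use the conventions of [BT]. Let $X$ be a Nakajima variety with Cartan matrix $\mathsf C$. Let $A=(\mathbb C^*)^s$ act through a splitting $\mathbf w=\mathbf w_1+\dots+\mathbf w_s$ of the framing. Fix $\xi=(\xi_1,\dots,\xi_s)\in X^A$, with dimension vectors $\mathbf v_k$, and put $\mu_k=\mathbf w_k-\mathsf C\mathbf v_k$. By [BT], the space $Y=\mathsf{QM}^\xi_{\mathbf d}(X)$ of based quasimaps is oriented $(-1)$-shifted symplectic, equivariantly for any subtorus $T\supset A$ of the Calabi–Yau torus that fixes $\xi$.

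It is admissible. Indeed, paths followed by the framing map $\mathcal J$ embed the bundles $\mathcal V_i$ in trivial bundles. This maps the unbased quasimap space to the product of the affine quiver variety and several Quot schemes. The map is injective, and it is proper by [CKM]. Hence $Y$ is finite over a product of based Quot schemes, and these are projective over affine schemes [N1].

**Corollary 3.5.** *If $\mu_2,\dots,\mu_{s-1}$ have no positive entries, then $\mathsf{QM}^\xi(X)$ has stable envelopes for the chamber $a_1>\dots>a_s$.*

*Proof.* The fixed locus is a union of products $\prod_k\mathsf{QM}^{\xi_k}_{\mathbf d_k}$, and every wall is of the form $\alpha=a_k-a_l$ with $k<l$. The tangent complex at a quasimap $f$ is $R\Gamma(f^*\mathbb T(-1))$, where $\mathbb T$ is the tangent complex of the target stack. By Riemann–Roch, its part of weight $a_k-a_l$ has rank
$$\mathbf d_l\cdot\mu_k-\mathbf d_k\cdot\mu_l .$$
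The obstruction theory is symmetric, so $J_\alpha$ is the sum of these ranks over all other pairs $k'<l'$.

On the attracting locus of $Y^\alpha$, the $k$-th summand of the limit is the largest subrepresentation killed by $\mathcal J_l$ of the summand framed by $\mathbf w_k+\mathbf w_l$. It has rank $\mathbf v_k$, and its degree $-\mathbf d_k$ is upper semicontinuous. So going down from $F$ to $F'$ replaces $(\mathbf d_k,\mathbf d_l)$ by $(\mathbf d_k-\gamma,\mathbf d_l+\gamma)$ with $\gamma\geq0$. Therefore
$$J_\alpha(F')-J_\alpha(F)=2\gamma\cdot\sum_{k<j<l}\mu_j\le0 .\qquad∎$$

The same condition on the middle shift appears in the coassociativity theorem for shifted Yangians [FKPRW].

**Example 3.6.** Let $X=T^*\mathrm{Gr}(2,3)$ and $\xi=\langle e_1,e_3\rangle$, so that $\mu_2=1$. Then $\mathsf{QM}^\xi_1=\mathbb A^1\times\operatorname{Tot}\mathcal O_{\mathbb P^1}(-1)$. For $\alpha=a_1-a_3$ we have $J_\alpha(F)=-1$ at the upper component, $J_\alpha(F')=1$ at the lower one, and $S^\alpha_{F'F}=\pm1/\alpha$. So (1) fails, and there is no stable envelope.

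# PART 2. R-MATRICES OF CALABI–YAU THREEFOLDS

## 4. Setup

### 4.1. Semistable sheaves

Keep the notation of §1.3. Let $\mathfrak M=\bigsqcup_d\mathfrak M_d$ be the stack of objects of $\mathcal C$, with good moduli space $\mathtt{JH}:\mathfrak M\to M$. Let $\mathfrak M^+$ be the stack of pairs $E'\subset E$ in $\mathcal C$. It has a map $\operatorname{gr}=(E',E/E')$ to $\mathfrak M\times\mathfrak M$ and a proper map $\operatorname{ev}=E$ to $\mathfrak M$.

By [JU], the stack $\mathfrak M$ has an orientation compatible with direct sums. Let $\varphi$ be its DT sheaf. The Euler form vanishes, so [KPS, Thm. B] gives isomorphisms
$$\zeta_{c,c'}:\varphi_c\boxtimes\varphi_{c'}\xrightarrow{\sim}\operatorname{gr}_*\operatorname{ev}^!\varphi_{c+c'},\qquad c,c'\in\pi_0(\mathfrak M).$$
Each of them is determined up to a sign, and they are associative up to sign.

### 4.2. Local models

We use the following local description [KPS, BDIKP]. Let $E=\bigoplus E_k\otimes\mathbb C^{\mathbf d_k}$ be polystable. Its Ext-quiver $Q$ is symmetric. Étale locally on $M$ near $E$, the stack $\mathfrak M$ is the critical locus of a function $f$ on a smooth stack $\mathfrak U$, which is an étale base change of the stack of representations of $Q$ over its coarse space. We call $\mathfrak U$ a *chart*.

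In a chart, $\varphi=\phi_f\mathbb Q^{\rm vir}$, and the same holds for $\varphi\boxtimes\varphi$ on the stack of graded representations. The map $\zeta$ is induced by the Thom isomorphism. These identifications are canonical up to sign. For these sheaves, $\phi_f$ commutes with pushforward to good moduli spaces.

We also need four facts about a symmetric quiver $Q$. Let $\mathrm{IC}_{\mathbf d}$ be the intersection complex of the coarse space if there are simple representations of dimension $\mathbf d\neq0$, and zero otherwise.

* **(Q1)** The complex $\mathtt{JH}_*\mathbb Q^{\rm vir}$ lies in perverse degrees $\geq1$, and ${}^p\mathcal H^1=\mathrm{IC}_{\mathbf d}$ [MR, DM].
* **(Q2)** If semistability equals stability, the pushforward of $\mathbb Q^{\rm vir}$ from the stable moduli space to the coarse space is $\mathrm{IC}_{\mathbf d}$ [To].
* **(Q3)** Let $P$ be the space of representations generated by a framing $\mathbf w>0$, and put $w=\mathbf w\cdot\mathbf d$. The pushforward of $\mathbb Q^{\rm vir}_P$ to the coarse space lies in perverse degrees $[1-w,w-1]$, and ${}^p\mathcal H^{1-w}=\mathrm{IC}_{\mathbf d}$. This is virtual smallness [MR].
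* **(Q4)** On perverse cohomology, the Hall products defined by Thom isomorphisms in the two orders differ by $(-1)^{\chi_Q(\mathbf d',\mathbf d'')}$ [DM, Cor. 6.11].

### 4.3. Framed moduli spaces

Call $n$ *$d$-large* if all sheaves in $\mathcal C$ of multiplicity at most $d$ are $n$-regular. Whenever we work in total multiplicity at most $d$, all framings are assumed $d$-large. Then $\mathcal V_n(E)=H^0(E(n))$ is exact, and defines a vector bundle of rank $w_n(d)=d\,p(n)$. For a possibly empty tuple $\mathbf n=(n_1,\dots,n_k)$, put $\mathcal V_{\mathbf n}=\bigoplus\mathcal V_{n_l}$, of rank $w_{\mathbf n}(d)$. Set
$$\mathfrak N_{\mathbf n,d}=\operatorname{Tot}_{\mathfrak M_d}(\mathcal V_{\mathbf n}\oplus\mathcal V_{\mathbf n}^\vee)\ni(E,i,j).$$

The torus $T=(\mathbb C^*)^k\times\mathbb C^*_\hbar$ scales $i_l$ with weight $-a_l$ and $j_l$ with weight $a_l+\hbar$. We write $\varphi$ also for the pullback of $\varphi$, shifted to be perverse. The good moduli space $N_{\mathbf n,d}$ is affine over $M_d$.

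Let $Y_{\mathbf n,d}\subset\mathfrak N_{\mathbf n,d}$ be the open locus where $i$ does not lie in $\mathcal V_{\mathbf n}(E')$ for any proper subobject $E'\subset E$ in $\mathcal C$. Thus $Y_{n,d}$ is a vector bundle over $P_{n,d}=\{j=0\}$. We grade $\mathbf F_{n,d}$ by identifying it with $H_{\mathbb C^*_\hbar}(Y_{n,d},\varphi)\otimes_{\mathbb Q[\hbar]}\mathbb K$.

Near a closed point, a vector bundle on $\mathfrak M$ is determined by its fibre as a representation of the stabilizer. So a chart for $\mathfrak M$ gives a chart for $\mathfrak N_{\mathbf n}$, modeled on a *symmetric* framed quiver with dimension vector $(\mathbf d,1)$. In this chart $Y_{\mathbf n,d}$ is the stable locus for the cyclic stability. In particular, $\pi:Y_{\mathbf n,d}\to N_{\mathbf n,d}$ is projective and $Y_{\mathbf n,d}$ is admissible.

For two tuples $\mathbf n,\mathbf n'$, let $\mathfrak N^+$ parametrize $(E'\subset E,i,j,i',j')$ with $i\in\mathcal V_{\mathbf n}(E')$ and $j'|_{\mathcal V_{\mathbf n'}(E')}=0$. Let $d',d''$ be the multiplicities of $E'$ and $E/E'$. As a vector bundle over $\mathfrak M^+$, the stack $\mathfrak N^+$ is a subbundle of $\operatorname{ev}^*\mathfrak N_{\mathbf{nn}'}$ of corank $w_{\mathbf n}(d'')+w_{\mathbf n'}(d')$. It surjects onto $\operatorname{gr}^*(\mathfrak N_{\mathbf n}\times\mathfrak N_{\mathbf n'})$ with kernel of the same rank. Hence $\zeta$ and the Thom isomorphism give
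$$\zeta^{\rm fr}:\varphi\boxtimes\varphi\xrightarrow{\sim}\operatorname{gr}_*\operatorname{ev}^!\varphi\qquad\text{on }\ \mathfrak N_{\mathbf n}\times\mathfrak N_{\mathbf n'} .$$
We include in $\zeta^{\rm fr}$ the bilinear sign $(-1)^{w_{\mathbf n'}(d')}$.

Put $\mathcal H_{\mathbf n}=\mathtt{JH}_*\varphi$ and $\mathcal P_{\mathbf n}=\pi_*\varphi$, both on $N_{\mathbf n}$. Pushforward along $\operatorname{ev}$ gives the Hall product
$$*:\oplus_*(\mathcal H_{\mathbf n}\boxtimes\mathcal H_{\mathbf n'})\to\mathcal H_{\mathbf{nn}'} .$$
The direct sum map $\oplus$ is finite, so $\oplus_*$ is perverse exact.

For example, take the vacuum of the framing $m$, with equivariant parameter $a$, and a class $y$ of multiplicity $d$. If $x$ runs over the Chern roots of $\mathcal V_m$, then
$$|0\rangle*y=\prod_x(x-a)\cdot y,\qquad y*|0\rangle=\prod_x(x-a-\hbar)\cdot y.\tag{2}$$

### 4.4. The choice of signs

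Let $A=(\mathbb C^*)^k$ act on $Y_{\mathbf n_1\cdots\mathbf n_k}$ by scaling $k$ nonempty tuples. The fixed locus is $F=\prod Y_{\mathbf n_l}$, and a chamber $\sigma$ is an ordering of the factors. The attracting set is $\operatorname{gr}^{-1}(F)$ in the corresponding stack of filtrations. So iterating $\zeta^{\rm fr}$ identifies $\operatorname{hyp}_\sigma\varphi$ with $\boxtimes_l\varphi$.

For two chambers, Lemma 2.2 gives a localized isomorphism
$$D_{\sigma'\sigma}=\operatorname{res}_{\sigma'}\operatorname{res}_\sigma^{-1}:\operatorname{hyp}_\sigma\varphi\to\operatorname{hyp}_{\sigma'}\varphi .$$

**Proposition 4.1.** *There are a homomorphism $|\cdot|:\pi_0(\mathfrak M)\to\mathbb Z/2$ and a choice of the signs of the $\zeta_{c,c'}$ with the following properties. The Hall product is associative and unital. For $k=2$, the leading term of $D_{-\sigma,\sigma}$ is the super flip, where a class of cohomological degree $q$ over the component $c$ has parity $q+|c|$.*

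*Proof.* By Lemma 2.3, the leading term of $D_{\sigma'\sigma}$ can be computed in a chart. There, after the Thom identifications, $D_{\sigma'\sigma}$ is a ratio of repelling Euler classes. The framed quiver is symmetric, so the leading term is constant. It is the product, over the pairs $\{l,l'\}$ ordered differently by $\sigma$ and $\sigma'$, of the signs
$$(-1)^{\chi_Q(\mathbf d_l,\mathbf d_{l'})}\cdot(-1)^{w_{\mathbf n_l}(d_{l'})+w_{\mathbf n_{l'}}(d_l)}.\tag{3}$$

The second factor is cancelled by the sign included in $\zeta^{\rm fr}$. The first does not involve the framing. As the framings vary, the spaces $F$ form a smooth cover of $\mathfrak M^k$. So the first factor defines, independently of charts, identifications between the sheaves $\operatorname{gr}_*\operatorname{ev}^!\varphi$ on $\mathfrak M^k$ for all orderings. These identifications are transitive. They are also compatible with iterated hyperbolic restriction, because the maps $D$ are, and because their leading terms are constant.

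Choose the $\zeta_{c,c'}$ arbitrarily, with $\zeta_{0,c}=\zeta_{c,0}=\mathrm{id}$. Every ordering and bracketing of $c_1,\dots,c_k$ now gives an isomorphism from $\boxtimes_l\varphi_{c_l}$ to one and the same sheaf. Any two of them differ locally by a sign. This sign is constant, since a DT sheaf has full support. Let $\omega(c,c',c'')$ be the sign for a change of brackets, and $\epsilon(c,c')$ the sign for a transposition. Being ratios of isomorphisms, they satisfy the pentagon and hexagon identities, and $\epsilon(c,c')\epsilon(c',c)=1$.

They therefore define a symmetric monoidal groupoid $\mathcal G$ with objects $\pi_0(\mathfrak M)$ and automorphism groups $\{\pm1\}$. By the group completion theorem [We, IV.4.8],
$$K_1(\mathcal G)=\varinjlim\operatorname{Aut}(c)=\{\pm1\}.$$
So $\mathcal G$ maps to a Picard groupoid, bijectively on automorphism groups. A Picard groupoid with $\pi_1=\{\pm1\}$ is determined up to equivalence by its group $\pi_0$ and the homomorphism $c\mapsto\epsilon(c,c)=:(-1)^{|c|}$ [JSt, §3]. It is thus equivalent to the one with trivial associator and symmetry $(-1)^{|c||c'|}$. The monoidal structure of the resulting functor is a system of signs $\eta(c,c')$, and we replace $\zeta$ by $\eta\zeta$. ∎

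We fix these signs and parities from now on.

## 5. The R-matrix

### 5.1. Perverse degrees

**Lemma 5.1.**

1. *For $d>0$, the complex $\mathcal H_{\emptyset,d}$ lies in perverse degrees $\geq1$.*
2. *For $\mathbf n\neq\emptyset$, the complex $\mathcal H_{\mathbf n}$ lies in perverse degrees $\geq0$. Restriction to the stable locus induces an isomorphism ${}^p\mathcal H^0(\mathcal H_{\mathbf n})\cong\mathcal P_{\mathbf n}$.*
3. *The Hall commutator $\oplus_*(\mathcal H_\emptyset\boxtimes\mathcal H_{\mathbf n})\to\mathcal H_{\mathbf n}$ vanishes on perverse cohomology.*

*Proof.* The statements are local and $\phi_f$ is exact, so we may work with constant sheaves on a chart. Part (1) is (Q1).

For (2), the stack of the framed quiver is the product of our chart with $B\mathbb C^*$. By (Q1) and (Q2), both sides are $\mathrm{IC}_{(\mathbf d,1)}$. The map is an isomorphism over the simple locus, hence everywhere.

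Part (3) follows from (Q4). Indeed, the sign in (Q4) for the framed quiver is the sign (3), which Proposition 4.1 identifies with the super flip. ∎

Set $\mathcal{BPS}_d={}^p\mathcal H^1(\mathcal H_{\emptyset,d})$. The map $\mathcal{BPS}_d[-1]\to\mathcal H_{\emptyset,d}$ is split injective by the integrality theorem [BDIKP]. By (1) and (3), its cohomology $\mathfrak g^{\rm BPS}$ is closed under commutators.

By (2), we have a map $\Psi:\mathcal P_{\mathbf n}\to\mathcal H_{\mathbf n}$ that is split by restriction. Any map from a perverse sheaf to $\mathcal H_{\mathbf n}$ factors uniquely through $\Psi$. So for nonempty tuples there is a unique morphism of perverse sheaves
$$S_{\mathbf n,\mathbf n'}:\oplus_*(\mathcal P_{\mathbf n}\boxtimes\mathcal P_{\mathbf n'})\to\mathcal P_{\mathbf{nn}'},\qquad \Psi S(v\otimes v')=\Psi v*\Psi v'.\tag{4}$$
The maps $S$ are associative, because the Hall product is.

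**Proposition 5.2.** *The map $S_{\mathbf n,\mathbf n'}$ is the stable envelope for the $\mathbb C^*$ scaling the first framing. More precisely, if $u$ is the parameter of this torus, then $\operatorname{res}\circ S=1+O(u^{-1})$ as a localized morphism of sheaves, and $\operatorname{res}\circ S-1$ is strictly triangular.*

*Proof.* Fix the total multiplicity $d$, and put $F_e=Y_{\mathbf n,e}\times Y_{\mathbf n',d-e}$. Consider a stable point of $\mathfrak N^+$ with $E'$ of multiplicity $e$. Its orbit has a limit in $N_{\mathbf{nn}'}$, hence in $Y_{\mathbf{nn}'}$. The subobject generated by $i$ lies in $E'$, so this limit lies in some $F_{e'}$ with $e'\le e$. Equality holds exactly on $\operatorname{gr}^{-1}(F_e)=\operatorname{Attr}(F_e)$. This gives the support condition and triangularity, and shows that the diagonal blocks are the identity.

By Lemma 2.3, an off-diagonal block has the form $c_0+O(u^{-1})$, where
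$$c_0:\oplus_*(\mathcal P_{\mathbf n,e}\boxtimes\mathcal P_{\mathbf n',d-e})\to\oplus_*(\mathcal P_{\mathbf n,e'}\boxtimes\mathcal P_{\mathbf n',d-e'})$$
is a morphism of perverse sheaves. We check that it vanishes in a chart.

The map $\operatorname{res}$ is the splitting of the attracting filtration given by the idempotents $1_{F_e}$ in localized cohomology. Both the filtration and the action of ambient cohomology classes commute with $\phi_f$. So $c_0$ is obtained by applying $\phi_f$ to the analogous map for constant sheaves.

There, the source and target are sums of sheaves $\oplus_*(\mathrm{IC}_{(\mathbf d',1)}\boxtimes\mathrm{IC}_{(\mathbf d'',1)})$. Every simple summand of such a sheaf is supported on the whole image of $\oplus$. The generic point of this image is a sum of two simple framed representations, and it determines $\mathbf d'$. For $e\neq e'$ the supports are therefore different, and $c_0=0$. ∎

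### 5.2. Proof of Theorem B

By Proposition 5.2, the maps $S$ are invertible after localization. Identify $Y_{(m,n)}$ with $Y_{(n,m)}$, and define
$$\check R_{m,n}=S_{n,m}^{-1}S_{m,n},\qquad R_{m,n}=\mathrm{flip}\circ\check R_{m,n}.$$
The diagonal $\mathbb C^*$ acts trivially on $Y$ and $N$, and $S$ is a morphism of perverse sheaves. Hence $R$ depends only on $u=a_1-a_2$ and $\hbar$. We have
$$\check R_{m,n}=(\operatorname{res}_{-\sigma}S_{n,m})^{-1}\,D_{-\sigma,\sigma}\,(\operatorname{res}_\sigma S_{m,n}).\tag{5}$$
So Propositions 4.1 and 5.2 give $R=1+r/u+O(u^{-2})$. Unitarity is immediate from the definition.

By associativity, each ordering of three framings gives a single triple product $S_{123},S_{213},\dots$. These are invertible after localization. They satisfy $S_{213}\check R_{12}=S_{123}=S_{132}\check R_{23}$, and likewise for the other orderings. Both sides of the braid relation are thus equal to $S_{321}^{-1}S_{123}$. This is the Yang–Baxter equation. ∎

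### 5.3. The classical r-matrix

Unitarity shows that $r$ is symmetric under the flip. Letting $a_3\to\infty$ or $a_1\to\infty$ in the Yang–Baxter equation gives
$$[R_{12},r_{13}+r_{23}]=0,\qquad[R_{23},r_{12}+r_{13}]=0.\tag{6}$$

By (5), the diagonal blocks of $r$ are computed from $D_{-\sigma,\sigma}$ alone. By (2), the block of $D_{-\sigma,\sigma}$ on $|0\rangle\otimes\mathbf F_{n,d}$ is multiplication by $\prod_x(x-a_1)/(x-a_1-\hbar)$. On this fixed component the classes $x-a_2$ do not depend on $u$. Expanding in $u^{-1}$, we get
$$(\langle0|\otimes1)\,r\,(|0\rangle\otimes v)=-\hbar\,w_m(d)\,v,\qquad v\in\mathbf F_{n,d}.\tag{7}$$

## 6. Symmetries of the R-matrix

### 6.1. The action of BPS classes

**Lemma 6.1.** *For $b\in\mathfrak g^{\rm BPS}$ there is a symmetry $e_b$ such that $\Psi(e_bv)=[b,\Psi v]$. The map $b\mapsto e_b$ is a morphism of Lie superalgebras. The map $b\mapsto e_b|0\rangle$ from $\mathfrak g^{\rm BPS}_d\otimes\mathbb K$ to $\mathbf F_{n,d}$ is injective.*

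The class $\Psi v*b$ vanishes on the stable locus. So $e_b$ is the usual Hall action of $b$ by Hecke modifications.

*Proof.* Consider the commutator $\oplus_*(\mathcal{BPS}\boxtimes\mathcal P_{\mathbf n})[-1]\to\mathcal H_{\mathbf n}$. It factors through ${}^p\tau_{\le1}\mathcal H_{\mathbf n}$, and it vanishes on ${}^p\mathcal H^1$ by Lemma 5.1(3). So it factors through $\Psi$, which defines $e_b$ for every tuple $\mathbf n$.

For a single framing, the framing torus acts trivially on $N_n$. The operator $e_b$ comes from a class in $\operatorname{Ext}^1$ between perverse sheaves, so by Lemma 2.3 it does not depend on the framing parameter. Hence it acts on $\mathbf F_n$.

Commutators are derivations, so (4) gives $e_bS=S\,\Delta(e_b)$ for both orderings. Hence $\Delta(e_b)$ commutes with $R$. The Jacobi identity gives $[e_b,e_{b'}]=e_{[b,b']}$.

Finally, by (2),
$$\Psi(e_b|0\rangle)=\Big(\prod_x(x-a-\hbar)-\prod_x(x-a)\Big)b\ \in\ H(\mathfrak M_d,\varphi)\otimes\mathbb K[a].$$
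The leading coefficient in $a$ is $\pm\hbar\,w_n(d)\,b$, which proves injectivity. ∎

### 6.2. The extreme matrix coefficient

For $d>0$ define
$$\rho_{m,n}:\mathbf F_{m,d}\to\mathbf F_{n,d},\qquad\rho_{m,n}(v)=(\langle0|\otimes1)\,r\,(v\otimes|0\rangle).$$
The next lemma bounds the root spaces from above.

**Lemma 6.2.** *The image of $\rho_{m,n}$ is contained in $\{e_b|0\rangle:b\in\mathfrak g^{\rm BPS}_d\otimes\mathbb K\}$.*

*Proof.* The R-matrix is a localized morphism of sheaves on $N_{(m,n),d}$. So $\rho_{m,n}$ is induced by a $\mathbb C^*_\hbar$-equivariant morphism $\mathcal P_{m,d}\to\mathcal P_{n,d}[2]$. These sheaves are supported on the closed subsets $N_{m,d}$ and $N_{n,d}$, which meet along the zero section $z:M_d\to N_{(m,n),d}$. By adjunction, the morphism factors as
$$\mathcal P_{m,d}\to z_*z^*\mathcal P_{m,d}\to z_*z^!\mathcal P_{n,d}[2]\to\mathcal P_{n,d}[2].$$

The preimage of $M_d$ in $Y_{n,d}$ is the zero section $P_{n,d}$. Let $q:P_{n,d}\to\mathfrak M_d$ be the projection. It is smooth of relative dimension $w=w_n(d)$. Base change gives
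$$z^!\mathcal P_{n,d}=\pi_*q^*\varphi,\qquad z^*\mathcal P_{n,d}=\pi_*q^*\varphi[2w].$$
By (Q3), the first complex lies in perverse degrees $\geq1$, and the second in degrees $\le-1$. The same holds for $m$. Hence the middle arrow factors through $({}^p\tau_{\le1}z^!\mathcal P_{n,d})[2]$.

Pullback along $q$ gives a map $\mathcal{BPS}_d[-1]\to{}^p\tau_{\le1}z^!\mathcal P_{n,d}$, and we claim that it is an isomorphism. In a chart, by (Q1) and (Q3), it comes from an endomorphism of $\mathrm{IC}_{\mathbf d}$. Over the simple locus this endomorphism is the isomorphism $H^0(B\mathbb C^*)\to H^0(\mathbb P^{w-1})$, which proves the claim.

So every class in the image of $\rho_{m,n}$ is the pushforward of some $q^*b$ from $P_{n,d}$ to $Y_{n,d}$. By the definition of the Hall product, this pushforward is $\pm e_b|0\rangle$. ∎

### 6.3. Proof of Theorem C

We first work in bounded multiplicity. An *$L$-symmetry* is a homogeneous family of operators $x$ between the spaces $\mathbf F_{n,d}$ with $d\le L$, such that $[\Delta x,r]=0$ in total multiplicity at most $L$. Here $n$ runs over all integers above some $L$-large one. A symmetry is an $L$-symmetry for every $L$.

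Let $x$ and $y$ be $L$-symmetries of degrees $d$ and $-d$, with $0<d\le L$. Apply their commutation relations to $|0\rangle\otimes v$, and take the vacuum coefficient in the first factor. By (7) and the linearity of $w_m$, we obtain
$$\hbar\,w_m(d)\,xv=(\langle0|\otimes1)\,r\,(x|0\rangle\otimes v),\tag{8}$$
$$\hbar\,w_m(d)\,yv=(\langle0|y\otimes1)\,r\,(|0\rangle\otimes v).\tag{9}$$

**Positive degrees.** Taking $v=|0\rangle$ and equal framings in (8), we see that $x|0\rangle\in\mathbf F_{m,d}$ lies in the image of $\rho_{m,m}$. Fix $m$. By Lemma 6.2 there is a class $b$ with $x|0\rangle=e_b|0\rangle$ in $\mathbf F_{m,d}$. Applying (8) to $x-e_b$ gives $x=e_b$ on every $\mathbf F_n$.

So every $L$-symmetry of positive degree equals some $e_b$. By Lemma 6.1 the class $b$ is unique, so for a symmetry it does not depend on $L$. This proves (1).

**The r-matrix.** Let $r^{(d)}$ be the component of $r$ that raises the multiplicity in the first factor by $d>0$. Let $(b_k)$ be a homogeneous basis of $\mathfrak g^{\rm BPS}_d$. By the first relation in (6), each matrix coefficient of $r^{(d)}$ in the second factor is an $L$-symmetry of the first factor, in the range where it is defined. By the previous step,
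$$r^{(d)}=\sum_ke_{b_k}\otimes f_k\tag{10}$$
for unique operators $f_k$ of degree $-d$, which do not depend on the framing of the first factor. By the second relation in (6), the $f_k$ are symmetries.

**Negative degrees.** Substituting (10) in (9) gives
$$\hbar\,w_m(d)\,y=\sum_k\langle0|y\,e_{b_k}|0\rangle\,f_k .\tag{11}$$

Next, consider the component of $r(|0\rangle\otimes e_{b_l}|0\rangle)$ in $\mathbf F_{m,d}\otimes|0\rangle$. By (10), it equals $\sum_ke_{b_k}|0\rangle\otimes f_ke_{b_l}|0\rangle$. By the symmetry of $r$ and (8), it equals $\hbar\,w_n(d)\,e_{b_l}|0\rangle\otimes|0\rangle$. Therefore
$$f_ke_{b_l}|0\rangle=\hbar\,w_n(d)\,\delta_{kl}\,|0\rangle.\tag{12}$$

In particular, the $f_k$ are linearly independent on each $\mathbf F_{n,d}$. So the coefficients expressing a symmetry $y$ through (11) do not depend on $m$ or $L$, and the $f_k$ form a basis of $\mathfrak g_{-d}$. By (12), the pairing in (2) is well defined and perfect, with dual bases $(f_k)$ and $(e_{b_k})$. Equation (10) and the symmetry of $r$ give (3).

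Finally, let $z\in\mathfrak g_e$. The relation $[\Delta z,r]=0$ gives
$$[z\otimes1,r^{(d)}]+[1\otimes z,r^{(d+e)}]=0 .$$
If $d$ and $d+e$ are nonzero, then by (3) this says that $\operatorname{ad}z:\mathfrak g_d\to\mathfrak g_{d+e}$ is minus the super transpose of $\operatorname{ad}z:\mathfrak g_{-d-e}\to\mathfrak g_{-d}$. This is the invariance asserted in (2). ∎
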